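# The phase transition of the vacant set of random interlacements is continuous in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all sufficiently large $d$, we prove that the vacant set of random interlacements on $\mathbb Z^d$ has no infinite cluster at the critical level $u_*$. We also prove the triangle condition, show that the critical exponents $\gamma$ and $\delta$ take their mean-field values $1$ and $2$, and show that $u_*=\log(2d)+o(1)$. The proof does not use the lace expansion.

## 1. Introduction

Let $G$ be the Green function of simple random walk on $\mathbb Z^d$, $d\ge3$, and let $g=G(0)$. The vacant set $\mathcal V^u$ of random interlacements satisfies $\mathbb P(K\subset\mathcal V^u)=e^{-u\operatorname{cap}(K)}$ for finite $K$, where $\operatorname{cap}\{0\}=1/g$. Write $\mathcal C^u$ for the vacant cluster of the origin, and set
$$\eta(u)=\mathbb P(|\mathcal C^u|=\infty),\qquad \tau_u(x)=\mathbb P(x\in\mathcal C^u),\qquad \chi(u)=\mathbb E|\mathcal C^u|,$$
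and $u_*=\inf\{u:\eta(u)=0\}$.

### Previous results

Sznitman [17] and Sidoravicius and Sznitman [16] proved that $0<u_*<\infty$. Teixeira [19] proved that the infinite cluster is unique and deduced that $\eta$ is continuous except possibly at $u_*$. He left open whether the vacant set percolates at $u_*$. Sznitman [18] proved that $u_*\sim\log d$ as $d\to\infty$.

The two off-critical phases are now well understood. Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira [5] proved that the transition is sharp, and Goswami, Rodriguez and Shulzhenko [7] proved strong local uniqueness. The critical behaviour has remained open; see the end of §1.2 in [5]. To my knowledge, neither continuity at $u_*$ nor the value of any critical exponent was known on $\mathbb Z^d$ for any $d$.

For Bernoulli percolation, Hara and Slade [8] established mean-field behaviour in high dimensions. Continuity in all dimensions was proved in 2026 through the Kozma–Nitzan inequality [11]; see [3, 10] for proofs and history. These arguments use the BK inequality, or the fact that the configuration outside an explored cluster is the same model on a smaller graph. The vacant set has neither property. It also lacks finite energy, and no exact solution like that of the metric-graph free field [13] is known.

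### The result

**Theorem.** There is $d_0$ such that the following hold for every $d\ge d_0$, with constants $0<c_d<C_d<\infty$.

**(a)** $\eta(u_*)=0$. Consequently $\eta$ is continuous on $[0,\infty)$.

**(b)** The triangle condition holds: $\sum_{x,y}\tau_{u_*}(x)\,\tau_{u_*}(y-x)\,\tau_{u_*}(y)<\infty$.

**(c)** For $0<\varepsilon\le1$, we have $c_d/\varepsilon\le\chi(u_*+\varepsilon)\le C_d/\varepsilon$.

**(d)** For $n\ge1$ and $0<\varepsilon\le1$,
$$c_d\,n^{-1/2}\le\mathbb P(|\mathcal C^{u_*}|\ge n)\le C_d\,n^{-1/2},\qquad \eta(u_*-\varepsilon)\le C_d\,\varepsilon .$$

**(e)** As $d\to\infty$, $2d\,\mathbb P(0\in\mathcal V^{u_*})\to1$. Equivalently, $u_*=\log(2d)+o(1)$.

I have not tried to estimate $d_0$. Dimensions $3\le d<d_0$ remain open, and I do not prove a matching lower bound on $\eta$.

### Method

As in [8], we assume a bound on the two-point function and prove a strictly better one. The improvement comes from differential inequalities of Aizenman–Newman type [1]; see [6] for another approach to mean-field behaviour through differential inequalities. There are three main ingredients.

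1. A BK inequality for *overlapping* witnesses, whose loss is exponential in the overlap (Lemma 2).
2. A multiscale estimate showing that vacant paths can be cut almost everywhere into pieces with negligible overlap (Proposition 5).
3. An elementary convolution inequality (Lemma 7). It rests on the fact that a few nearly orthogonal nonzero vectors cannot sum to zero. It lets us close the argument although our differential inequalities lose constant factors.

We use the Harris–FKG inequality and the Mecke formula for Poisson processes [12], together with the following four results.

* **(E1)** [19, Theorem 1.1 and Corollary 1.2]. For each $u$ there is a.s. at most one infinite vacant cluster. The function $\eta$ is left-continuous, and it is continuous on $[0,u_*)$.
* **(E2)** [18, Theorem 0.1]. $u_*/\log d\to1$ as $d\to\infty$.
* **(E3)** [5, Theorem 1.2(i)]. For $u>u_*$ the radius of $\mathcal C^u$ has a stretched-exponential tail. In particular, $|\mathcal C^u|$ has all moments.
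* **(E4)** [14, Theorem 1.1]. Let $E_1,E_2$ be increasing events for the vacant set, supported on sets of diameter at most $r$ at mutual distance $L$. For $0<\varepsilon<1$,
$$\mathbb P_u(E_1\cap E_2)\le\mathbb P_{(1-\varepsilon)u}(E_1)\,\mathbb P_{(1-\varepsilon)u}(E_2)+C_d(r+L)^d e^{-c_d\varepsilon^2uL^{d-2}} .$$

## 2. Preliminaries

Constants $c,C$ do not depend on $d$, on the parameters $u,s$, or on any length scale. We choose $d_0$ last and always assume $d\ge d_0$. Put $\lambda=\log d$. In Sections 2–5 we fix $u\in(u_*,u_*+1]$, so that $1\le u\le2\lambda$ by (E2).

Paths are self-avoiding and nearest-neighbour, and their *size* is their number of vertices. Let $\delta_0$ be the indicator of the origin, $A$ the indicator of its $2d$ neighbours, and $D=A/(2d)$. We write $\|\hat f\|_j$ for the $L^j$ norm of the Fourier transform of $f$ under the uniform probability measure on $[-\pi,\pi]^d$. Fourier inversion for convolutions involving $G$ is justified by approximating $G$ with $\sum_m z^mD^{*m}$ as $z\uparrow1$.

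### 2.1 The Green function

**Lemma 1.** For each fixed $j$ and all large $d$:

1. $\|\hat D\|_j+\|\hat G-1\|_j\le C_jd^{-1/2}$.
2. $G(x)\le g-1\le C/d$ for $x\ne0$, and $G(x+y)\ge G(x)G(y)/2$ for all $x,y$.
3. $G(x)\le C/|x|_\infty$ and $\sum_xG(x)^{100/99}\le C$. In particular, $\sum_{x\in U}G(x)\le C|U|^{1/100}$.
4. $\sum_{|x|_\infty\le R}G(x)\le CdR^2$ for $R\ge1$.

*Proof.* The function $\hat D$ is an average of $d$ i.i.d. bounded centred variables, so $\|\hat D\|_j\le C_jd^{-1/2}$. By Jensen's inequality, $\int(1-\hat D)^{-j}$ is nonincreasing in $d$, and it is finite for $d>2j$. Since $\hat G-1=\hat D/(1-\hat D)$, Hölder's inequality gives (1). It also gives $g-1=\int\hat D^2/(1-\hat D)\le C/d$.

A walk from $x\neq0$ must visit a neighbour of $0$ before it visits $0$, so $G(x)\le G(e_1)=g-1$. The Markov property gives $G(x+y)\ge G(x)G(y)/g$. This proves (2).

Next, $\sum_m\binom{m+j-1}{j-1}D^{*m}(x)=G^{*j}(x)\le C_j$. Taking $j=201$ gives $D^{*m}\le Cm^{-200}$. Hence $D^{*m}$ has $\ell^{100/99}$ norm at most $Cm^{-2}$, and (3) follows by summing over $m$.

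For (4), project onto three coordinates. This gives a three-dimensional walk that moves with probability $3/d$ at each step. ∎

### 2.2 Obstacles

For $s\ge0$, retain each site of $\mathcal V^u$ independently with probability $e^{-s}$, and call the resulting set $V$. Until Section 6, "vacant" and $\leftrightarrow$ refer to $V$.

The set $V$ is the complement of the union of a Poisson process of *obstacles*. These are the ranges of the interlacement trajectories, together with singletons of intensity $s$ per site. For finite sets $S,S'$, let $I(S,S')$ be the intensity of obstacles meeting both. For $x\ne y$,
$$I(\{x\},\{y\})=u\Big(\frac2g-\frac2{g+G(x-y)}\Big)\le2uG(x-y).\tag{2.1}$$
We call $S_1,\dots,S_k$ *separated* if $\sum_{i<j}I(S_i,S_j)\le1$.

**Lemma 2 (BK with overlaps).** Let $\mathcal S_1,\dots,\mathcal S_k$ be countable families of finite sets, and let $a\ge0$. Then
$$\mathbb P\Big(\exists\text{ vacant }S_i\in\mathcal S_i\text{ with }\sum_{i<j}I(S_i,S_j)\le a\Big)\le e^a\prod_i\mathbb P(\text{some member of }\mathcal S_i\text{ is vacant}).$$

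*Proof.* We add weights to the splitting argument of van den Berg and Kesten [2]. We may assume that the families are finite. Let $U$ be the union of all their members.

For nonempty $Z\subset U$, let $\xi_Z$ indicate that no obstacle has trace $Z$ on $U$. These variables are independent. Let $\theta_Z$ be the mean of $\xi_Z$, and take independent copies $\xi_Z^1,\dots,\xi_Z^k$. Given $(S_1,\dots,S_k)$, let $n_Z$ be the number of $i$ such that $S_i$ meets $Z$. For a collection $\mathcal Z$ of traces, put
$$\Phi_{\mathcal Z}=\max_{(S_i)}\ \prod_{Z\in\mathcal Z}\ \prod_{i:\,S_i\cap Z\ne\emptyset}\xi_Z^i\ \prod_{Z\notin\mathcal Z:\,n_Z\ge1}\theta_Z^{\,n_Z-1}\xi_Z .$$

We claim that $\mathbb E\Phi_{\mathcal Z}\le\mathbb E\Phi_{\mathcal Z\cup\{Z\}}$ for $Z\notin\mathcal Z$. Condition on all variables not indexed by $Z$, and write $\theta=\theta_Z$. Let $v_0\le v_1$ be the values of $\Phi_{\mathcal Z}$ when $\xi_Z=0$ and $\xi_Z=1$. We always have $\Phi_{\mathcal Z\cup\{Z\}}\ge v_0$, which settles the case $v_0=v_1$.

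If $v_1>v_0$, a tuple attaining $v_1$ has $n=n_Z\ge1$. With probability $\theta^n$, this tuple gives $\Phi_{\mathcal Z\cup\{Z\}}\ge\theta^{1-n}v_1$. The conditional mean of $\Phi_{\mathcal Z\cup\{Z\}}$ is therefore at least
$$(1-\theta^n)v_0+\theta v_1\ge(1-\theta)v_0+\theta v_1 ,$$
which proves the claim.

When $\mathcal Z$ contains all traces, $\mathbb E\Phi_{\mathcal Z}$ is the product in the statement. On the event in the statement, $\Phi_\emptyset\ge e^{-a}$, because $n-1\le\binom n2$. ∎

The next lemma needs no assumption on the overlap. Let $V_S$ be the complement of the union of the obstacles that do not meet $S$. For $n\le\infty$, let $\tau^{(n)}(x)$ be the probability that a vacant path of size at most $n$ joins $0$ to $x$. Put
$$\Gamma=\delta_0+2u(G-\delta_0).$$

**Lemma 3.** Enumerate a countable family of finite sets, and condition on the event that $S$ is its first vacant member. Then $V$ is stochastically dominated by the unconditioned $V_S$. If $0\in S$, the conditional probability that a vacant path of size at most $n$ joins $0$ to $x$ is at most
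$$\sum_{y\in S}\ \sum_{|z|_\infty\le n}\Gamma(z-y)\,(\delta_0+A*\tau^{(n)})(x-z).\tag{2.2}$$

*Proof.* Given that $S$ is vacant, $V$ has the law of $V_S$. The further condition that no earlier member is vacant is decreasing in $V$, so Harris–FKG gives the domination.

Now consider a path from $x$ to $0$ in $V_S$. Let $z$ be its first vertex that lies in $S$ or on an obstacle meeting $S$. Either $z=x$, or the path joins $x$ to a neighbour of $z$ within $V$. Sum over $z$. When $z\notin S$, use the Mecke formula, (2.1), and the fact that adding an obstacle can only destroy connections. ∎

### 2.3 The bootstrap hypothesis

Set
$$\rho=e^{-u/g-s},\quad \kappa=2d\rho,\quad \tau(x)=\mathbb P(0\leftrightarrow x),\quad t=\tau/\rho,\quad \sigma=t-\delta_0,\quad X=\sum_x\sigma(x).$$
Thus $\sigma(0)=0$, and for $x\neq0$, $\sigma(x)$ is the probability of $0\leftrightarrow x$ given that $0$ is vacant. It is nonincreasing in $s$. Harris–FKG gives
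$$\kappa D\le\sigma,\qquad\text{so}\qquad \kappa\le X\quad\text{and}\quad\kappa(s)=e\,\kappa(s+1)\le eX(s+1).\tag{2.3}$$
Counting retained paths gives $X(2\lambda)\le\sum_{n\ge1}(2/d)^n\le4/d$.

Let $\mathrm{Piv}(x)$ be the set of vertices that lie on every vacant path from $0$ to $x$, with $\mathrm{Piv}(x)=\emptyset$ if there is no such path. Russo's formula, applied conditionally on $\mathcal V^u$, gives
$$-\partial_s\sigma(x)=\rho^{-1}\,\mathbb E|\mathrm{Piv}(x)\setminus\{0\}| .\tag{2.4}$$
By (E3) and dominated convergence, $s\mapsto\sigma$ is continuously differentiable in $\ell^1$.

Let $p$ be a large even absolute constant, to be fixed before Proposition 5. Our hypothesis is
$$\mathbf H(s):\qquad \|\hat\sigma_s\|_p\le1\qquad\text{and}\qquad \varepsilon X(s+\varepsilon)\le\lambda\ \text{ for all }0<\varepsilon\le1 .$$
Since $\|\hat\sigma\|_p^p=\sigma^{*p}(0)$, the hypothesis $\mathbf H(s)$ implies $\mathbf H(s')$ for all $s'>s$. It also implies
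$$\kappa\le e\lambda,\qquad\|\widehat{A*\tau}\|_{p/2}\le C_p\lambda d^{-1/2},\qquad\sum_x\tau^{(n)}(x)\le e(1+\lambda n).\tag{2.5}$$
The first bound follows from (2.3), and the second from $A*\tau=\kappa D*t$. For the third, a path of size at most $n$ survives an increase of $s$ by $1/n$ with probability at least $1/e$ (compare [15]).

## 3. Tangled paths are rare

Assume $\mathbf H(s)$ throughout this section.

### 3.1 Definitions

Consider a finite lattice tree with at most three leaves, for example a path. Two vertices $x,y$ at tree distance $m\geq1$ are *in contact* if $G(x-y)>m^{-4}$. An edge is *covered* if it lies between two vertices in contact. Otherwise it is *free*.

A given edge lies between at most $2m$ pairs of vertices at tree distance $m$. Hence the sum of $2uG(x-y)$ over all pairs on opposite sides of a free edge is at most
$$4u\sum_{m\ge1}m\min(C/d,\,m^{-4})\le C\lambda d^{-1/2}.\tag{3.1}$$
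In particular, **deleting a bounded number of free edges leaves separated pieces.**

The pieces left after deleting all free edges are called *atoms*. Every edge of an atom is covered within the atom itself.

A path of size $n$ is *tangled* if it has more than $\varphi(n)n$ covered edges, where
$$\varphi(n)=\frac1{10}\Big(1-\frac1{\log(n+20)}\Big).$$
At least four fifths of the edges of an untangled path are free. In particular, every atom of a path is either a single vertex or tangled.

An *$N$-chain* is a sequence of at most $N$ distinct vertices whose steps are nearest-neighbour, except for at most $40$ *jumps* $x\to y$ with $G(x-y)\ge N^{-140}$. A *circuit* of size $N\ge2$ is a cyclic sequence of exactly $N$ distinct vertices that obeys the same rule and has at least one designated jump. Every path or circuit of size at most $N$ is an $N$-chain. Let $B_N(x)$ be the set of endpoints of vacant $N$-chains starting at $x$.

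By Lemma 1(2), there are no tangled paths and no circuits of size less than $d^{1/150}$.

### 3.2 Many occurrences of a rare pattern

**Lemma 4.** There is an absolute integer $C_0\ge150$, independent of $p$, such that the following hold for $N\ge d^{1/150}$.

1. $\mathbb E|B_N(0)|^6\le N^{C_0}$.
2. If $E_y$ is the translate by $y$ of an event $E_0$, then $\mathbb P(E_y\text{ occurs for some }y\in B_N(0))\le N^{C_0}\,\mathbb P(E_0)^{1/2}$.
3. Let $\mathcal S$ be a translation-invariant family of $N$-chains, each with at most $40N^{1/5}$ vertices. Let $q$ be the probability that $0$ lies on a vacant member of $\mathcal S$. For every integer $K\geq1$ and all $N\ge N_0(K)$,
$$\mathbb P\big(\text{some vacant $N$-chain through $0$ contains $\lceil\sqrt N\rceil$ disjoint members of }\mathcal S\big)\le(N^{C_0}\sqrt q)^K .$$
Here containment and disjointness refer to vertex sets.

*Proof.* **An auxiliary graph.** Define a random graph $\mathcal G$ on $\mathbb Z^d$, with a loop at each vertex. Join $x$ and $y$ in each of the following cases:

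* they are lattice neighbours, or $G(x-y)\ge N^{-140}$;
* a vacant path of size at most $N$ joins them;
* they lie on a common obstacle and $|x-y|_\infty\le N^{141}$.

We claim that the degree $\Delta$ of the origin satisfies
$$\mathbb E\Delta^k\le C_kN^{Ck}\qquad\text{for all }k\ge1.\tag{3.2}$$
There are at most $N^C$ edges of the first kind at $0$, by Lemma 1(3) and $d\le N^{150}$.

Let $Q$ be the number of edges of the second kind at $0$. Write $\mathbb EQ^{k+1}$ as a sum over endpoints $x_1,\dots,x_k,x$. Apply (2.2) to the first vacant union of $k$ paths of size at most $N$ from $0$ to $x_1,\dots,x_k$. With (2.5) and Lemma 1(4), this gives
$$\mathbb EQ^{k+1}\le\mathbb EQ^k\cdot kN\cdot CudN^2\cdot Cd\lambda N .$$
Also $\mathbb EQ\le C\lambda N$ by (2.5).

For the third kind, a Poisson$(u/g)$ number of trajectories visit $0$. Each consists of a simple random walk and a second walk conditioned not to return to $0$, an event of probability $1/g\ge1/2$. By Lemma 1(4) and the Markov property, the time a walk spends in a box of radius $R$ has $k$th moment at most $k!\,(CdR^2)^k$. This proves (3.2).

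**Counting walks.** We use the following version of a classical inequality for finite graphs. In any translation-invariant random graph,
$$\mathbb E\,\#\{\text{walks of length }k\text{ from }0\}\le\mathbb E\Delta^k.\tag{3.3}$$
To prove it for $k\ge2$, give the walk $x_0,\dots,x_k$ the weight $w=\prod_{0<i<k}\deg(x_i)^{-1}$. The AM–GM inequality gives
$$1\le\frac1{k-1}\sum_{0<i<k}w\deg(x_i)^{k-1}.$$
Sum over walks, take expectations, and in the $i$th term translate $x_i$ to the origin. The walks with $x_i=0$ have total weight $\Delta$, so (3.3) follows.

Every point of $B_N(0)$ is within $\mathcal G$-distance $81$ of $0$. An $r$-tuple of such points can therefore be encoded by a walk of length $162r$. Hence
$$\mathbb E|B_N(0)|^r\le C_rN^{Cr},\tag{3.4}$$
which gives (1). By translation invariance, the probability in (2) is at most $\mathbb E[|B_N(0)|;E_0]$. So (2) follows from Cauchy–Schwarz.

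**Proof of (3).** Suppose that the event occurs. The union $U$ of the $\lceil\sqrt N\rceil$ members has at most $CN^{0.7}$ vertices. By (2.1) and Lemma 1(3), the sum of $I$ over all pairs of these members is at most $Cu|U|^{1.01}$. For $K$ uniformly chosen members, the sum of $I$ over pairs therefore has mean at most $C_K\lambda N^{-0.29}\le1$. So some $K$ of the members are separated.

For $y=(y_1,\dots,y_K)$, enumerate the separated tuples $S=(S_1,\dots,S_K)$ of members of $\mathcal S$ with $y_i\in S_i$. Let $P_y(S)$ be the probability that $S$ is the first vacant one. We identify $S$ with its union. By Lemma 3, the probability in (3) is at most
$$\sum_y\sum_SP_y(S)\,\mathbb P(V_S\text{ contains an $N$-chain through }0,y_1,\dots,y_K).\tag{3.5}$$

Consider such a chain in $V_S$. Mark a vertex of the chain with $i\geq1$ if it lies in $S_i$ or on an obstacle meeting $S_i$. Put $S_0=\{0\}$ and mark the origin with $0$. Every mark is used.

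By Lemma 1(3), every $N$-chain has diameter at most $N^{141}/2$. So a vertex marked $i$ is $\mathcal G$-adjacent to a point of $S_i$. Unmarked vertices belong to $V$, so consecutive marked vertices are within $\mathcal G$-distance $83$.

It follows that there is a tree on $\{0,\dots,K\}$, rooted at $0$, with the following property. For each $i\ge1$, with parent $i'$, there are points $a_i\in S_i$ and $b_i\in S_{i'}$ within $\mathcal G$-distance $85$ of each other. Put $a_0=0$, and write
$$b_i=a_{i'}+v_i,\qquad y_i=a_i+w_i .$$
Note that $v_i=0$ when $i'=0$.

In (3.5), take a union bound over the tree and the points $a_i,b_i$. Fix the tree and $(a,v,w)$. By Lemma 2, the sum of $P_y(S)$ over compatible tuples $S$ is at most $e\prod_iq_i$, where
$$q_i=\mathbb P(\text{a vacant member of $\mathcal S$ contains $0$, $w_i$, and $v_j$ for every child $j$ of $i$}).$$
This bound does not depend on $a$.

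We now sum over $a$ with $v$ fixed. Add all the edges $\{x,x+v_i\}$ to $\mathcal G$, which increases degrees by at most $2K$. A depth-first traversal of the tree encodes each admissible $a$ by a walk of length $172K$. By (3.2) and (3.3), the expected number of admissible $a$ is at most $C_KN^{CK}$, uniformly in $v$.

Finally, if $i$ has $r_i$ children, Cauchy–Schwarz and (3.4) give
$$\sum_{v,w}\prod_iq_i\le\prod_i\mathbb E\big[|B_N(0)|^{1+r_i};\ 0\text{ lies on a vacant member}\big]\le C_K\,q^{K/2}N^{CK},$$
because $\sum_i r_i\le K$. The number of trees depends only on $K$, so (3) follows. ∎

### 3.3 The multiscale estimate

Fix the absolute constants
$$\alpha_1=100C_0,\qquad\alpha_2=400\alpha_1,\qquad J=40\alpha_2,\qquad p=2J .$$

**Proposition 5.** For every $N$,
$$\mathbb P(0\text{ lies on a vacant tangled path of size }N)\le N^{-\alpha_1},$$
$$\mathbb P(0\text{ lies on a vacant circuit of size }N)\le N^{-\alpha_2}.$$

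*Proof.* Both events are empty for $N<d^{1/150}$. For larger $N$ we use induction. Let $m=\lfloor N^{1/10}\rfloor$. Divide the path or circuit into consecutive *blocks* of $m$ vertices, leaving fewer than $m$ vertices over.

Let $M$ be the event that some vacant $N$-chain through $0$ contains either

* $\lceil\sqrt N\rceil$ disjoint tangled paths of size $m$, or
* $\lceil\sqrt N\rceil$ disjoint circuits with sizes in $[N^{1/20},40N^{1/5}]$.

For each of these two families, the induction hypothesis gives $N^{C_0}\sqrt q\le N^{-2}$. Lemma 4(3) with $K=\alpha_2$ then yields
$$\mathbb P(M)\le2N^{-2\alpha_2}.\tag{3.6}$$

**Circuits.** Let $\ell=\lceil N^{1/20}\rceil$, and measure distances along the circuit. Call a block *linked* if it contains a vertex $x$ such that $G(x-y)\ge N^{-3}$ for some vertex $y$ of the circuit at distance at least $\ell$ from $x$.

*Case 1: some block is unlinked, has no jump, and is untangled.*

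This block has at least $m/2$ free edges at distance more than $\ell$ from its ends. Call the vertex just before the first of these edges the *root*. Delete that edge and any $J$ of the others. This leaves $J$ paths and one $N$-chain.

These pieces are separated. Indeed, two vertices in different pieces at distance less than $\ell$ both lie in the block, on opposite sides of a deleted edge, so (3.1) applies to them. Since the block is unlinked, all other pairs contribute at most $2uN^2N^{-3}$ in total.

Let $E_y$ be the event that $y$ is such a root for some vacant circuit of size $N$. There are at least $cm^J$ choices of the deleted edges. Summing Lemma 2 over their positions gives
$$cm^J\,\mathbb P(E_0)\le e\sum_x\big((A*\tau)^{*J}*A\big)(x)\,\mathbb P(x\in B_N(0))\le2ed\,N^{C_0}.$$
Here we used $(A*\tau)^{*J}\le\|\widehat{A*\tau}\|_J^J\le1$, which follows from (2.5). By Lemma 4(2), the probability that $0$ lies on a vacant circuit in Case 1 is at most $CN^{2C_0-J/20}\le N^{-\alpha_2}/2$.

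*Case 2: there is no such block.*

We show that $M$ occurs. We may assume that fewer than $\sqrt N$ blocks are tangled. Then all but $\sqrt N+40$ of the blocks are linked. Choose $cN^{9/10}$ pairwise nonadjacent linked blocks, and in each a pair $(x,y)$ as in the definition.

Group the chosen vertices $x$ according to their partner $y$. From a group of size one, keep the pair $\{x,y\}$. In a larger group, match the vertices $x$ with each other, leaving out at most one. Call the resulting pairs *chords*. There are at least $cN^{9/10}$ chords, and each vertex belongs to at most two. The ends of a chord are at distance at least $\ell$, and $G\ge N^{-7}$ between them by Lemma 1(2). Greedily select $cN^{17/20}$ chords whose ends are all at mutual distance at least $\ell$.

Partition the circuit into at most $2N^{4/5}$ jump-free arcs, each with at most $N^{1/5}$ vertices. Form the multigraph whose vertices are the arcs and whose edges are the selected chords.

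As long as half of these edges remain, the multigraph has a cycle of length at most $40$, where loops and double edges count as cycles. Otherwise it would contain a simple subgraph of minimum degree at least $cN^{1/20}$ and girth greater than $40$. A ball of radius $19$ in that subgraph would have at least $cN^{19/20}>2N^{4/5}$ vertices, which is impossible.

Such a cycle gives a circuit: use its chords as jumps and join them along its arcs. The size $n$ of this circuit lies in $[\ell,40N^{1/5}]$, and its jumps satisfy $G\ge N^{-7}\ge n^{-140}$. Delete the arcs that were used. This removes at most $40N^{1/5}$ chords. We can therefore repeat the construction $\lceil\sqrt N\rceil$ times, so $M$ occurs.

Together with (3.6), this proves the bound for circuits of size $N$.

**Tangled paths.** Suppose first that the path has a contact at path distance at least $N^{1/100}$. Then it contains a circuit with size in $[N^{1/100},N]$. By Lemma 4(2) and the circuit bound, this has probability at most
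$$N^{C_0}\big(N^{1-\alpha_2/100}\big)^{1/2}\le N^{-\alpha_1}/2 .$$

Now suppose that there is no such contact and that $M$ fails. Then fewer than $\sqrt N$ blocks are tangled. Every covered edge is covered within its own block, or lies within $N^{1/100}$ of the end of a block, or is in the leftover part. The number of covered edges is thus at most
$$\varphi(m)N+m\sqrt N+3N^{1.01}/m+m\le\big(\varphi(m)+N^{-0.08}\big)N\le\varphi(N)N,$$
since $\varphi(N)-\varphi(m)\ge c/\log N$. So the path is not tangled. With (3.6), this completes the induction. ∎

Cauchy–Schwarz, Lemma 4(1) and Proposition 5 give the estimate we will use most:
$$\Xi:=\sum_{N\ge d^{1/150}}N\,\mathbb E\big[|B_N(0)|^3;\ 0\text{ lies on a vacant tangled path of size }N\big]\le d^{-10}.\tag{3.7}$$

## 4. Differential inequalities

**Proposition 6.** Suppose that $s\le2\lambda$ and that $\mathbf H(s)$ holds. Then there is a function $r\ge0$ with $\sum_xr(x)\le d^{-6}$ such that
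$$-\partial_s\sigma\le4\kappa\,D*t*t+r.\tag{4.1}$$
Moreover,
$$-\partial_sX\ge X+X^2-d^{-1/3}(1+X)^2.\tag{4.2}$$

*Proof.* Note that $\rho\ge d^{-4}$. Let $\gamma_x$ be the first vacant path from $0$ to $x$ in a fixed enumeration, or the empty set if there is none.

**Upper bound.** The number of edges of $\gamma_x$ is at least $|\mathrm{Piv}(x)\setminus\{0\}|$. If $\gamma_x$ is untangled, this number is at most $5/4$ times the number of its free edges. By Lemma 2, the expected number of free edges is at most
$$e(\tau*A*\tau)(x)=e\rho\kappa(D*t*t)(x).$$
Take $r(x)=\rho^{-1}\mathbb E[|\gamma_x|;\ \gamma_x\text{ is tangled}]$, whose sum is at most $\Xi/\rho\le d^{-6}$. Then (4.1) follows from (2.4).

**Two auxiliary bounds.** Define
$$f(z)=\rho^{-1}\sum_b\mathbb P(z\in\gamma_b),\qquad k(v)=\rho^{-1}\sum_a\mathbb P(0\leftrightarrow a,\ 0\leftrightarrow v),$$
$$\pi(z)=\rho^{-1}\sum_y\mathbb P(\text{some vacant tangled path from $0$ to $y$ contains }z).$$
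By (3.7), $\sum_z\pi(z)\le d^{-6}$.

Cut $\gamma_b$ at the free edges that bound the atom containing $z$; there are at most two. That atom is either $\{z\}$ or tangled. So Lemma 2 gives
$$f\le e\big(1+\kappa(1+X)\big)\,(\delta_0+A*\tau)*(\delta_0+\pi).\tag{4.3}$$
Applying (2.2) with $S=\gamma_a$ and $n=\infty$ gives
$$k\le f*\Gamma*(\delta_0+A*\tau).$$

Put $\psi=2u(G-\delta_0)+A*\tau+\pi$ and $\Psi=\delta_0+\psi$. The function $\psi$ is nonnegative and even, and $\|\hat\psi\|_8\le C\lambda d^{-1/2}$ by Lemma 1(1) and (2.5). Away from the origin we obtain
$$f\le C\lambda(1+X)(\Psi^{*2}-\delta_0),\qquad k\le C\lambda(1+X)(\Psi^{*4}-\delta_0).\tag{4.4}$$

**Lower bound.** Let $\mathbb P^0$ be the law conditioned on $0$ being vacant. It is the law of the Poisson process of obstacles that avoid $0$. Translating the pivotal vertex in (2.4) to the origin gives
$$-\partial_sX=X+\sum_{a,b\ne0}\mathbb P^0\big(a\leftrightarrow b\text{ in $V$ but not in }V\setminus\{0\}\big).\tag{4.5}$$

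Fix $a\ne0$, and take independent samples $\omega_1,\omega_2$ of $\mathbb P^0$. Let $F$ be the cluster of $a$ in $V(\omega_1)\setminus\{0\}$, which is finite. Form a configuration $\omega$ by taking the obstacles that meet $\{a\}\cup F$ or a neighbour of $F$ from $\omega_1$, and all other obstacles from $\omega_2$. The obstacles taken from $\omega_1$ are those revealed by exploring $F$. So $\omega$ has law $\mathbb P^0$, and it has the same cluster $F$.

Suppose that $a\leftrightarrow0$ in $\omega_1$. Let $W_a$ be the union of $F$ and the obstacles taken from $\omega_1$. If $b\leftrightarrow0$ in $\omega_2$ and $\gamma_b(\omega_2)\setminus\{0\}$ avoids $W_a$, then this path is vacant in $\omega$ and $b\notin F$. The event in (4.5) then occurs in $\omega$. Therefore
$$-\partial_sX\ge X+X^2-\sum_{z\ne0}f(z)h(z),\qquad\text{where } h(z)=\sum_{a\ne0}\mathbb P^0(a\leftrightarrow0,\ z\in W_a).$$

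If $z\in W_a$, then either $z\in F$, or an obstacle contains both $z$ and a neighbour $w$ of some $v\in F$. When $w\ne z$ we use the Mecke formula and (2.1). When $w=z$ we drop the condition on the obstacle. This yields
$$h\le(\delta_0+\Gamma*A)*(k\mathbf 1_{\mathbb Z^d\setminus\{0\}}).$$
By (4.4),
$$\sum_{z\ne0}f(z)h(z)\le C\lambda^2(1+X)^2\,\big[(\Psi^{*2}-\delta_0)*(\delta_0+\Psi*A)*(\Psi^{*4}-\delta_0)\big](0).$$
Expand the bracket. Each term is a convolution of between two and seven factors $\psi$ and at most one factor $A$. Since $\|\hat A\|_8\le C\sqrt d$, Hölder's inequality bounds each term by $C\lambda^2d^{-1/2}$. Finally $C\lambda^4d^{-1/2}\le d^{-1/3}$, which proves (4.2). ∎

## 5. Closing the bootstrap

Write $Y_j=\|\hat\sigma\|_j$. For even $j\ge2$, let $T_j=\sigma^{*j}(0)=Y_j^j$, and let $T_0=1$. The next lemma uses only that $\sigma$ is nonnegative, vanishes at $0$, and is invariant under the lattice symmetries.

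**Lemma 7.** For even $j\ge0$,
$$T_{j+2}\le\frac{(j+2)^4}{d}\,X^2\,T_j.$$
In particular, $Y_j\le C_jXd^{-1/2}$ for even $j\geq2$.

*Proof.* Let $n=j+2$. Suppose that nonzero vectors $x_1,\dots,x_n$ sum to zero. Take the inner product of their sum with the longest of them. This shows that some pair satisfies
$$|x_i\cdot x_l|\ge|x_i||x_l|/n,\qquad i\neq l.\tag{5.1}$$
By lattice symmetry, for every $x\ne0$,
$$\sum_{y\neq0}\sigma(y)\frac{(x\cdot y)^2}{|x|^2|y|^2}=\frac Xd .$$
By Markov's inequality, the pairs satisfying (5.1) have total $\sigma\otimes\sigma$-mass at most $n^2X^2/d$. Once this pair is fixed, the sum over the other $j$ vectors is at most $\sup\sigma^{*j}=T_j$. There are at most $n^2$ choices of $(i,l)$. ∎

**Proposition 8.** For every $u\in(u_*,u_*+1]$ and $s\ge0$, the hypothesis $\mathbf H(s)$ holds. Moreover, $Y_p\le Cd^{-1/2}$ and $\kappa\le2e$.

*Proof.* Wherever $X\le1$, all the assertions follow from Lemma 7 and (2.3). So assume $X(0)>1$, and choose $s_1\le2\lambda$ with $X(s_1)=1$.

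The two quantities bounded in $\mathbf H(s)$, namely $Y_p(s)$ and $\sup_{\varepsilon}\varepsilon X(s+\varepsilon)$, are continuous in $s$. So there is a smallest $s_0\in[0,s_1]$ at which $\mathbf H(s_0)$ holds.

**Step 1: the susceptibility.** On $[s_0,s_1]$, (4.2) gives $-X'\ge X^2/2$. Hence, for $s\ge s_0$ and $0<\varepsilon\le1$,
$$\varepsilon X(s+\varepsilon)\le2,\qquad\kappa(s)\le2e.\tag{5.2}$$
Changing variables from $s$ to $X$, we also get, for $s\in[s_0,s_1]$,
$$s_1-s\le\int_s^{s_1}X^{1/2}\le4,\qquad\int_s^{s_1}X\le2\log X(s).\tag{5.3}$$

**Step 2: an inequality for $T_j$.** Let $j\ge2$ be even. Convolve (4.1) with $j\sigma^{*(j-1)}$, evaluate at $0$, and expand $t*t=\delta_0+2\sigma+\sigma^{*2}$. In the first term use $\kappa D\le\sigma$. In the other two use $\kappa|\hat D|\le2e$. This gives, on $[s_0,s_1]$,
$$-T_j'\le C_j\big(Y_j^j+Y_{j+1}^{j+1}+d^{-6}Y_j^{j-1}\big).\tag{5.4}$$

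**Step 3: $Y_{p+2}$ grows slowly.** By Cauchy–Schwarz and Lemma 7,
$$Y_{j+1}^{j+1}\le(T_jT_{j+2})^{1/2}\le C_jd^{-1/2}XT_j .$$
Therefore $-Y_j'\le C_j(1+d^{-1/2}X)Y_j+C_jd^{-6}$. Take $j=p+2$, and apply Gronwall's inequality starting from $Y_{p+2}(s_1)\le Cd^{-1/2}$. By (5.3),
$$Y_{p+2}(s)\le Cd^{-1/2}X(s)^{C/\sqrt d}.$$

**Step 4: $Y_p$ stays small.** Use (5.4) with $j=p$, and bound $Y_p$ and $Y_{p+1}$ by $Y_{p+2}$. For large $d$ this gives
$$-T_p'\le Cd^{-p/2}X^{1/2}.$$
Integrating with (5.3), we find that $Y_p(s)\le Cd^{-1/2}$ on $[s_0,s_1]$.

This bound and (5.2) show that both inequalities of $\mathbf H(s_0)$ hold with room to spare. By continuity and the minimality of $s_0$, we have $s_0=0$. ∎

## 6. Proof of the Theorem

From now on $s=0$ unless stated otherwise. All the estimates above hold for every $u\in(u_*,u_*+1]$, and $\chi=\rho(1+X)$. As $u\downarrow u_*$, the sets $\mathcal V^u$ increase to $\mathcal V^{u_*}$. Hence $\tau_u\uparrow\tau_{u_*}$ and $\chi(u)\uparrow\chi(u_*)$.

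### 6.1 Parts (a) and (b)

Proposition 8 gives $\sigma^{*j}(0)\le Cd^{-j/2}$ for $j=2,3$. By Fatou's lemma, the same bounds hold at $u_*$. Therefore
$$\tau_{u_*}^{*3}(0)\le(1+C/d)\,e^{-3u_*/g},\qquad\sum_x\tau_{u_*}(x)^2<\infty .$$
This proves (b).

By Harris–FKG and the uniqueness in (E1), $\tau_{u_*}(x)\ge\eta(u_*)^2$ for every $x$. So $\eta(u_*)=0$. The remaining statements in (E1) now show that $\eta$ is continuous everywhere. ∎

### 6.2 The susceptibility diverges

We show that $\chi(u_*)=\infty$. Suppose instead that $\chi(u_*)<\infty$. Let $Q_n$ be the probability that $0$ lies on a vacant path of size $n$. The following estimates are uniform in $u\in(u_*,u_*+1]$.

If $0$ lies on such a path, then a vacant path of size $\lceil n/2\rceil$ starts at $0$. If this path is untangled and $n$ is large, there are at least $cn^{\alpha_1}$ ways to cut it at $\alpha_1$ free edges. Lemma 2 and Proposition 5 give
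$$Q_n\le Cn^{-\alpha_1}\big(1+\chi\,(2d\chi)^{\alpha_1}\big)\le C_d\,n^{-\alpha_1}.$$
Apply Lemma 4(3) to the family of all paths of size $\lfloor N^{1/10}\rfloor$. For every $K$, we obtain $Q_N\le N^{-K}$ for all large $N$. By monotone convergence, this also holds at $u_*$.

Let $\Theta(L,v)$ be the probability that $\mathcal V^v$ joins $[-L,L]^d$ to the boundary of $[-2L,2L]^d$. A path of size $L$ has capacity at most $L$. It therefore survives an increase of the level by $2/L$ with probability at least $e^{-2}$. A union bound gives $\Theta(L,u_*-2/L)\le1/L$ for all large $L$.

Take $L_0$ large, and set $L_k=100^kL_0$ and $v_k=u_*-1/L_0-1/L_k$. A crossing at scale $L_{k+1}$ contains two crossings at scale $L_k$, in boxes at distance at least $L_k$. There are at most $C_d$ choices of these boxes. So (E4) gives
$$\Theta(L_{k+1},v_{k+1})\le C_d\Big(\Theta(L_k,v_k)^2+L_k^d\,e^{-c_dL_k^{d-4}}\Big).$$
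By induction, $\Theta(L_k,v_k)\le1/L_k$ for all $k$. Hence $\eta(u_*-1/L_0)=0$, which contradicts the definition of $u_*$. ∎

### 6.3 Part (c)

By (E3), $\chi$ is locally Lipschitz on $(u_*,\infty)$. The Poisson form of Russo's formula expresses $-\chi'$ as the sum over $x$ of the expected intensity of trajectories whose addition disconnects $0$ from $x$. Any trajectory that meets $\mathrm{Piv}(x)$ does so, and any that does so must meet $\gamma_x$. Thus, almost everywhere,
$$\sum_x\mathbb E\operatorname{cap}(\mathrm{Piv}(x))\le-\chi'(u)\le\sum_x\mathbb E|\gamma_x| .$$
By §6.2, $X\ge1$ for $u$ near $u_*$. For such $u$, the proof of (4.1) bounds the right side by $C\rho X^2$.

For the left side, let $P_x$ be the set of pivotal vertices that are single-vertex atoms of $\gamma_x$. A vertex $z\in P_x$ is in contact with no other vertex of $\gamma_x$. Hence
$$\sum_{y\in P_x}G(z-y)\le g+2\sum_{m\ge1}m^{-4}\le4,$$
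and so $\operatorname{cap}(P_x)\ge|P_x|/4$.

By (2.4) and (4.2), $\sum_x\mathbb E|\mathrm{Piv}(x)|\ge\rho X^2/2$. Vertices in larger atoms are counted by the $\pi$ term of (4.3), so they contribute at most $C\rho d^{-6}X^2$ to this sum. It follows that $-\chi'\ge c\rho X^2$.

Thus $c_d\le(1/\chi)'\le C_d$ near $u_*$. Since $1/\chi(u)\to0$ as $u\downarrow u_*$, part (c) follows for small $\varepsilon$. Monotonicity extends it to all $\varepsilon\le1$. ∎

### 6.4 Part (d)

**Upper bounds.** We use the entropy method of [4, 9]. Explore the cluster of $0$ one vertex at a time, revealing the previously unseen trajectories through each queried vertex. Stop when the cluster is exhausted or $n$ vacant vertices have been found. There are at most $1+2d|\mathcal C|$ queries. At level $v$, each query reveals a Poisson process of total intensity at most $v$.

Let $1\le w<v$. By the chain rule, the relative entropy of the exploration at level $v$ with respect to that at level $w$ is at most
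$$\big(v\log(v/w)-v+w\big)\big(1+2d\chi(v)\big)\le(v-w)^2\big(1+2d\chi(v)\big).$$
Relative entropy dominates $\big(\sqrt{\mathbb P_w(E)}-\sqrt{\mathbb P_v(E)}\big)^2$ for any event $E$ determined by the exploration. Hence
$$\mathbb P(|\mathcal C^w|\ge n)\le\frac{2\chi(v)}n+2(v-w)^2\big(1+2d\chi(v)\big).$$
Now use (c). Taking $w=u_*$ and $v=u_*+n^{-1/2}$ gives the upper bound on the critical tail. Taking $w=u_*-\varepsilon$ and $v=u_*+\varepsilon$, and letting $n\to\infty$, gives the bound on $\eta$.

**A second moment bound.** We claim that
$$\mathbb E|\mathcal C^u|^2\le2e(1+2d\chi)^3\le C_d\chi^3\qquad\text{for }u\in(u_*,u_*+1].\tag{6.1}$$
If $0,a,b$ are connected, take a minimal vacant tree containing them. It consists of three legs, possibly trivial, that meet at a centre. Cut the free edges leaving the atom of the centre; there are at most three. By Lemma 2,
$$\mathbb E|\mathcal C^u|^2\le e(1+2d\chi)^3\sum_{x_1,x_2,x_3}\mathbb P(E_{x_1,x_2,x_3}).$$
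Here $E_{x_1,x_2,x_3}$ is the event that there is a vacant tree with no free edge, consisting of three legs from $0$ to $x_1,x_2,x_3$.

The one-vertex tree contributes at most $1$. In any other such tree, say that leg 1 is the longest. Among the contacts between leg 1 and the other legs, take one whose endpoint on leg 1 is farthest from $0$. Say that its other endpoint is on leg 2; if there is no such contact, take either of the other legs as leg 2.

Every edge of leg 1 is then covered within the path formed by legs 1 and 2. At least half the edges of this path are covered, so it is tangled. If its size is $N$, then $x_1,x_2,x_3\in B_N(0)$. The sum above is therefore at most $1+\Xi\le2$, which proves (6.1).

**Lower bound.** By (6.1) and the upper bound on the critical tail, for $R\ge1$,
$$\mathbb E\big[|\mathcal C^u|;\ |\mathcal C^u|>R\chi^2\big]\le\frac{C_d\chi}R,\qquad\mathbb E\big[|\mathcal C^u|;\ |\mathcal C^u|<\chi^2/R\big]\le\frac{C_d\chi}{\sqrt R}.$$
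Fix $R=R(d)$ so large that these two terms sum to at most $\chi/2$. Then
$$\mathbb P(|\mathcal C^{u_*}|\ge\chi^2/R)\ge\mathbb P(|\mathcal C^u|\ge\chi^2/R)\ge\frac1{2R\chi}.$$
Since $\chi(u)$ takes all sufficiently large values, the lower bound follows. ∎

### 6.5 Part (e)

Let $\kappa_*=2d\,e^{-u_*/g}$.

For the lower bound, cut $\gamma_x$ at its first free edge, if it has one. The first atom is either $\{0\}$ or tangled. Lemma 2, with $a=C\lambda d^{-1/2}$ from (3.1), gives
$$\chi\le(\rho+d^{-10})(1+2d\,e^a\chi).$$
Divide by $\chi$ and let $u\downarrow u_*$. By §6.2, this gives $\kappa_*\ge1-o(1)$ as $d\to\infty$.

For the upper bound, fix $\varepsilon\in(0,1)$. For large $d$ and $u$ near $u_*$, there is $s_\varepsilon\le2\lambda$ with $X(s_\varepsilon)=\varepsilon$. On $[0,s_\varepsilon]$, (4.2) gives $-X'\ge(1-o(1))X(1+X)$. Integrating, we find
$$s_\varepsilon\le(1+o(1))\log(1+1/\varepsilon).$$
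By (2.3),
$$\kappa(0)=e^{s_\varepsilon}\kappa(s_\varepsilon)\le e^{s_\varepsilon}\varepsilon\le1+\varepsilon+o(1).$$
Let $u\downarrow u_*$, then $d\to\infty$, and then $\varepsilon\downarrow0$. This shows that $\kappa_*\to1$. Since $g=1+O(1/d)$, it follows that $u_*=\log(2d)+o(1)$. ∎
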